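\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\wX}{\widetilde X}
\newcommand{\wD}{\widetilde\Delta}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vd}{\vec d}

\begin{document}
\title[Dominating harmonic maps to buildings]{Dominating harmonic maps to buildings with a prescribed spectral curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

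\begin{abstract}
Let $\Sigma$ be a spectral curve over a closed Riemann surface $X$. Consider the harmonic maps from the universal cover of $X$ to Bruhat--Tits buildings of residue characteristic zero whose differential is prescribed by $\Sigma$. We show that one of them dominates all the others: each is obtained from it by a folding map. For these targets this proves the universal building conjecture of Katzarkov, Noll, Pandit and Simpson, in every rank, and $\Sigma$ may be singular, reducible or non-reduced. The dominating map is the generic point of a system of coordinates on all such maps. As an application, along almost every ray of the Hitchin base the Hitchin representation dominates its fiber to leading order.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed Riemann surface of genus $g\ge 2$, with universal cover $\wX$ and fundamental group $\Gamma$. A reductive representation $\rho:\Gamma\to\SL_n(\C)$ has an equivariant harmonic map from $\wX$ to the symmetric space, and hence a Higgs field. The characteristic polynomial
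\begin{equation}\label{charpoly}
\lambda^n+q_2\lambda^{n-2}+\dots+q_n
\end{equation}
of the Higgs field defines a point $q=(q_2,\dots,q_n)$ of the Hitchin base, and a \emph{spectral curve} $\Sigma\subset T^*X$. The representations with a given $q$ form a \emph{Hitchin fiber} $\mathcal F_q$. This article asks whether a spectral curve determines a largest object, which dominates everything else with that spectral curve.

For $n=2$, Deroin and Tholozan \cite{DT} proved that the Fuchsian representation in $\mathcal F_q$ dominates the whole fiber in the length spectrum. The Hitchin representation is conjectured to do so for every $n$; see \cite{DT,BG1}. Dai and Li \cite{DL} proved this, for translation lengths, in the fibers of $n$-Fuchsian representations. Barman and Gupta \cite{BG1,BG2} proved the analogous statement for \emph{bending fibers}, where one fixes the moduli of the Fock--Goncharov or shear-bend coordinates, and they asked how the two kinds of fiber are related.

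The question has a counterpart at infinity. Put $t\cdot q=(t^2q_2,\dots,t^nq_n)$. As $t\to\infty$, the rescaled harmonic maps of representations in $\mathcal F_{t\cdot q}$ have limits with values in Euclidean buildings, whose differential is given by $\Sigma$ \cite{KNPS1,Mo,SS}. For $n=2$ the building is a tree. Every limit then factors through the leaf space of a measured foliation of $q_2$, by a map which may fold edges together \cite{DDW,FW}. Katzarkov, Noll, Pandit and Simpson \cite{KNPS1} conjectured that a smooth spectral curve of any degree has a \emph{universal} harmonic map to a building, which plays the role of this leaf space. They verified this for an example of degree three. A reduction procedure aimed at $n=3$, in the absence of BPS states, is developed in \cite{KNPS2,KPS}, and the limits of Hitchin representations for $q=(0,q_3)$ are described in \cite{LTW}. As far as we know, the conjecture has remained open for $n\geq3$.

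For a valued field $K$, let $\B(K)$ be the Bruhat--Tits building of $\GL_n(K)$, whose points are norms on $K^n$, and let $\vd=(d_1\ge\dots\ge d_n)$ be its vector-valued distance. Our valued fields have residue characteristic zero; conventions are in \S\ref{fields}. For decreasing vectors, write $a\preceq a'$ if $a_1+\dots+a_m\le a_1'+\dots+a_m'$ for all $m$, with equality for $m=n$. Both the Hilbert length $a_1-a_n$ and the Euclidean length are monotone for this order.

Let $\Delta\subset X$ be the finite set where the number of distinct roots of \eqref{charpoly} is not maximal, and let $\wD$ be its preimage in $\wX$. Away from $\Delta$ the roots, listed with multiplicity, are locally holomorphic $1$-forms $\lambda_1,\dots,\lambda_n$. We write $f_i$ for a local primitive of $-2\operatorname{Re}\lambda_i$.

\begin{defn}[$\Sigma$-map]\label{sigmamap}
A continuous map $h:\wX\to\B(K)$ is a \emph{$\Sigma$-map} if near each point of $\wX\setminus\wD$ there is a basis $e_1,\dots,e_n$ of $K^n$ such that
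\begin{equation}\label{chart}
h(x)\Big(\sum_i a_ie_i\Big)=\max_i|a_i|\exp f_i(x).
\end{equation}
\end{defn}

\begin{defn}[Domination]
A map $\psi:\B(K')\to\B(K)$ is a \emph{folding map} if it carries every germ of a Weyl chamber onto a germ of a Weyl chamber, preserving $\vd$. A map $h'$ \emph{dominates} $h$ if $h=\psi\circ h'$ for a folding map $\psi$.
\end{defn}

By compactness, a bounded part of an apartment is covered by finitely many polyhedra, bounded by walls, on each of which a folding map is an isometry. By the triangle inequality, $\vd(\psi N,\psi N')\preceq\vd(N,N')$ for all $N,N'$. Our main result is the following.

\begin{thm}\label{main}
For every $n$ and every point $q$ of the Hitchin base, there are a valued field $\KK$ and a $\Sigma$-map $h_\Sigma:\wX\to\B(\KK)$ which dominates every $\Sigma$-map $h:\wX\to\B(K)$, for every valued field $K$. In particular
\[
\vd\big(h(x),h(y)\big)\preceq\vd\big(h_\Sigma(x),h_\Sigma(y)\big)\quad\text{for all }x,y\in\wX .
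\]
\end{thm}

\noindent\textbf{Remarks.}
\textit{(i) The curve $\Sigma$ may be singular, reducible or non-reduced, and there is no condition on BPS states. The maps $h$ need not be equivariant.}

\smallskip\noindent
\textit{(ii) The conjecture in \cite{KNPS1} allows arbitrary buildings as targets. We treat Bruhat--Tits buildings over commutative fields of residue characteristic zero. These include all the buildings which arise in the WKB problems that motivated the conjecture.}

\smallskip\noindent
\textit{(iii) The harmonic maps of \cite{KNPS1} are required to satisfy \eqref{chart} only outside a singular set of codimension two. By Lemma \ref{lens} this gives the same class of maps.}

\medskip
Let $\vec\ell_\rho(\gamma)$ be the decreasing vector of logarithms of the absolute values of the eigenvalues of $\rho(\gamma)$. The theorem attaches to each spectral curve a length spectrum which bounds the whole Hitchin fiber at infinity.

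\begin{cor}\label{bound}
For every $q$ and $\gamma\in\Gamma$, the limit
\[
\vec L_\Sigma(\gamma)=\lim_{m\to\infty}\tfrac1m\,\vd\big(h_\Sigma(\gamma^mx),h_\Sigma(x)\big)
\]
exists. If $t_j\to\infty$ and $\rho_j\in\mathcal F_{t_j\cdot q}$, then every accumulation point of $\vec\ell_{\rho_j}(\gamma)/t_j$ is $\preceq\vec L_\Sigma(\gamma)$.
\end{cor}

When $\Sigma$ is reduced and irreducible, the construction also gives a representation $\rho_\Sigma$ of $\Gamma$ over a valued field, with an equivariant $\Sigma$-map that dominates all equivariant ones (Proposition \ref{equivariant}). Generically it computes the asymptotic lengths exactly.

\begin{thm}\label{generic}
For almost every $q$ and every $\gamma\in\Gamma$,
\[
\lim_{t\to\infty}\ \sup_{\rho\in\mathcal F_{t\cdot q}}\Big\|\tfrac1t\,\vec\ell_\rho(\gamma)-\vec\ell_{\rho_\Sigma}(\gamma)\Big\|=0 .
\]
In particular, the Hitchin representation in $\mathcal F_{t\cdot q}$ dominates this fiber up to an error $o(t)$ for each $\gamma$, both in Hilbert length and in translation length.
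\end{thm}

This does not prove the conjecture of Deroin and Tholozan, which asks for an inequality with no error term. It would be interesting to know whether the Hitchin section attains $\vec L_\Sigma$ along every ray.

The proof of Theorem \ref{main} follows the plan of \cite{BG1}, with the Hitchin fiber in place of the bending fiber. We put coordinates on all $\Sigma$-maps. Each coordinate ranges over a closed unit disc, subject to the condition that certain polynomials take unit values. The map $h_\Sigma$ is obtained by replacing each coordinate by an indeterminate of absolute value one. Distances are computed from minors, so the ultrametric inequality gives domination of distances. Freeness of certain modules over a ring of weak dimension two upgrades this to a folding map of the whole building.

The main work is to show that the coordinates are free. A $\Sigma$-map is described by transition matrices across the edges of a cell decomposition, with one equation at each vertex. At a point of $\wD$ the equation is solved by rational functions. At the other vertices, an error in the $(i,j)$ entry is pushed along an edge on which $f_i-f_j$ decreases, and this makes the error smaller.

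The last idea is a discrete version of the spectral networks of Gaiotto, Moore and Neitzke \cite{GMN}; compare the order-by-order construction of Kuwagaki \cite{Ku}. That fibers of this kind should be affinoid tori is part of the picture of Kontsevich and Soibelman \cite{KS}. The arguments with monotone paths in \S\ref{paths} go back to \cite{KNPS1}. The equation in \S\ref{closing} is of a type familiar from Stokes data and braid varieties \cite{Bo,CGGS}.

\section{Preliminaries}

\subsection{Valued fields and buildings}\label{fields}
Let $k$ be the fraction field of the group algebra $\Q[\R]$, with the absolute value $|\sum a_c\varpi^c|=\max\{\exp c: a_c\ne0\}$. A \emph{valued field} is an extension $K$ of $k$ with a non-archimedean absolute value extending this one. Thus $|K^*|=\R_{>0}$. Every non-archimedean field of residue characteristic zero embeds in such a field. We write $\OO\supset\mm$ for the valuation ring and its maximal ideal.

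A basis $\ee=(e_1,\dots,e_n)$ is \emph{orthogonal} for a norm $N$ on $K^n$ if $N(\sum a_ie_i)=\max|a_i|N(e_i)$. The building $\B(K)$ is the set of norms which have an orthogonal basis. The norms with a given orthogonal basis form an apartment. We use the following standard facts \cite{Pa1}.

Any two points $N,N'$ have a common orthogonal basis, and $\vd(N,N')$ is the list of the numbers $\log(N'(e_i)/N(e_i))$ in decreasing order. Norms induce norms on exterior powers, and $\exp(d_1+\dots+d_m)$ is the operator norm of the identity of $\Lambda^mK^n$ from $N$ to $N'$. In orthonormal bases, it is the largest absolute value of an $m\times m$ minor of the change of basis. One has $N(e_1\wedge\dots\wedge e_n)\le\prod N(e_i)$, with equality exactly for orthogonal bases.

Germs of Weyl chambers at $N$ correspond to complete flags in the reduction modulo $\mm$ of the unit ball of $N$. Such a germ lies in the apartment of any orthonormal basis whose reduction is adapted to the flag. Extension of scalars embeds one building in another. Completing $K$ does not change $\B(K)$, so we may take the targets of $\Sigma$-maps to be over complete fields.

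\begin{lem}\label{between}
Suppose $\vd(N_0,N_2)=\vd(N_0,N_1)+\vd(N_1,N_2)$. Let $\ee$ be orthogonal for $N_0$ and $N_2$, ordered so that $\log(N_2(e_i)/N_0(e_i))=d_i(N_0,N_2)$. Then $\ee$ is orthogonal for $N_1$, and $\log(N_1(e_i)/N_0(e_i))=d_i(N_0,N_1)$.
\end{lem}
\begin{proof}
Normalize so that $N_0(e_i)=1$, and put $a=\vd(N_0,N_1)$. The vector $\alpha=e_1\wedge\dots\wedge e_m$ is stretched maximally from $N_0$ to $N_2$. By additivity it is stretched maximally in both steps, so $N_1(\alpha)=\exp(a_1+\dots+a_m)$. In the same way, using minimal stretching, $\beta=e_m\wedge\dots\wedge e_n$ has $N_1(\beta)=\exp(a_m+\dots+a_n)$.

View $\beta$ as an element of $\Lambda^{m-1}(K^n)^*\otimes\Lambda^nK^n$ and contract it with $\alpha$. This gives
\[
N_1(e_m)\,N_1(e_1\wedge\dots\wedge e_n)\le N_1(\alpha)N_1(\beta),
\]
that is, $N_1(e_m)\le\exp a_m$. The product of these bounds is $N_1(e_1\wedge\dots\wedge e_n)$. So they are equalities and $\ee$ is orthogonal.
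\end{proof}

\subsection{Charts and monotone paths}\label{paths}
A \emph{sheet} is a maximal set of indices whose roots are identically equal. We give these indices the same primitive. Let $Z\subset\wX$ be a set on which the $f_i$ have been chosen. A basis is a \emph{chart} for $h$ on $Z$ if \eqref{chart} holds for all $x\in Z$. Adding a constant to $f_i$ amounts to rescaling $e_i$.

The \emph{size} of a matrix at $x$ is its operator norm for the norm \eqref{chart}:
\[
|g|_x=\max_{i,j}|g_{ij}|\exp\big(f_i(x)-f_j(x)\big).
\]
Let $G(Z)$ be the group of matrices with $|\det g|=1$ and $|g|_x\le1$ for all $x\in Z$. If $\ee$ is a chart on $Z$, then $\ee g$ is a chart on $Z$ if and only if $g\in G(Z)$.

Consider a path which avoids $\wD$, except possibly at its initial point. It is \emph{monotone} if each $f_i-f_j$ is either strictly monotone or constant along it. In the second case $i$ and $j$ are \emph{tied}. We number the roots along a monotone path so that $f_i-f_j$ is non-decreasing for $i<j$. A piecewise $C^1$ monotone path $c$ avoiding $\wD$ is \emph{regular} if $df_i(\dot c)\neq df_j(\dot c)$ whenever $\lambda_i\ne\lambda_j$.

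\begin{lem}\label{factor}
Let $J$ be a subarc of a monotone path, let $x$ be an interior point of $J$, and let $g\in G(J)$. Then $g=g_+g_-$, where $g_+$ has size at most one on the path up to $x$, and $g_-$ has size at most one on the path from $x$ on. Both determinants have absolute value one. Moreover $|g_--1|_x\le\exp(-\delta)$, where $\delta>0$ does not depend on $g$ or $K$.
\end{lem}
\begin{proof}
Use the blocks of tied indices. An entry outside the diagonal blocks has size at most one on $J$, and its size is strictly monotone. So it has size less than one at $x$. Hence the principal block minors of $g$ are units. Gaussian elimination gives $g=g_+g_-$ in $G(J)$, with $g_+$ block upper triangular and $g_-$ block lower unipotent. The sizes of the entries of $g_+$ are non-decreasing along the path. The sizes of the entries of $g_--1$ decrease at a rate which depends only on the path.
\end{proof}

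\begin{lem}\label{along}
A $\Sigma$-map has a chart along every monotone path. In particular, if $x$ precedes $y$ on the path, then
\begin{equation}\label{wkb}
\vd\big(h(x),h(y)\big)=\big(f_i(y)-f_i(x)\big)_{i}.
\end{equation}
\end{lem}
\begin{proof}
Suppose that $\ee$ and $\ee g$ are charts on two consecutive subarcs which overlap in $J$. By Lemma \ref{factor}, $\ee g_+=(\ee g)g_-^{-1}$ is a chart on their union. By compactness this proves the lemma for paths avoiding $\wD$. If the path starts on $\wD$, then \eqref{wkb} extends to the initial point by continuity. Now apply Lemma \ref{between} to a common orthogonal basis for the two endpoints.
\end{proof}

\begin{lem}\label{lens}
Each $x\in\wX\setminus\wD$ has a neighborhood, depending only on $\Sigma$, with the following property. Every map $h$ which satisfies \eqref{wkb} along regular paths has a chart on it.
\end{lem}
\begin{proof}
In a local coordinate, choose a direction $\xi$ on which the $df_i$ of distinct sheets take distinct values at $x$. Put $x_\pm=x\pm r\xi$ with $r$ small. For all $y$ near $x$, the broken line from $x_-$ through $y$ to $x_+$ is regular. By Lemma \ref{between}, a common orthogonal basis of $h(x_-)$ and $h(x_+)$, suitably ordered and scaled, is a chart at all these $y$.
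\end{proof}

Suppose that a continuous map satisfies \eqref{chart} locally outside a closed set of codimension two. A regular path can be perturbed to avoid this set, so \eqref{wkb} holds by Lemma \ref{along} and continuity. This justifies Remark (iii).

\subsection{Limits of harmonic maps}
Let $t_j\to\infty$ and $\rho_j\in\mathcal F_{t_j\cdot q}$, and fix a non-principal ultrafilter $\omega$. Let $\mathbb F$ be the Robinson field. Its elements are represented by complex sequences $(a_j)$ with $|a_j|^{1/t_j}$ bounded, and its absolute value is $\lim_\omega|a_j|^{1/t_j}$. It contains $k$ by $\varpi^c\mapsto(\exp ct_j)$.

Regard the harmonic map of $\rho_j$ as a family of Hermitian norms $h_j(x)$ on $\C^n$, conjugated to be standard at a base point. By Simpson's estimate \cite[Lemma 2.7]{Si}, $h_j$ is $Ct_j$-Lipschitz, where $C$ depends only on $X$ and $q$. Hence, by \cite{Pa2}, the $\rho_j$ define a representation $\rho:\Gamma\to\SL_n(\mathbb F)$, and $h=\lim_\omega h_j^{1/t_j}$ is an equivariant Lipschitz map to $\B(\mathbb F)$. The vector distances and the vectors $\vec\ell_{\rho_j}(\gamma)$, divided by $t_j$, converge along $\omega$ to those of $h$ and $\rho$.

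The next statement is a form of the WKB estimates of \cite{Mo,SS}. We include a proof because our Higgs bundles vary with $j$.

\begin{prop}\label{limit}
The limit $h$ is a $\Sigma$-map. In particular, equivariant $\Sigma$-maps exist for every $q$.
\end{prop}
\begin{proof}
By Lemma \ref{lens} it suffices to check \eqref{wkb} along a regular path $c$. Rescale the domain by $t_j$ about any sequence of points of $c$. The harmonic maps are then uniformly Lipschitz, so modulo isometries they subconverge smoothly to a harmonic map on $\C$. Its Higgs field $\phi$ is bounded and has constant eigenvalues.

By the Bochner formula, the Laplacian of $|\phi|^2$ is a positive combination of $|D\phi|^2$ and $|[\phi,\phi^*]|^2$. A bounded subharmonic function on $\C$ is constant, so $\phi$ is parallel and normal. It follows that, in a suitable unitary frame along $c$, flat sections satisfy
\[
\dot w=t_j\big(\operatorname{diag}(df_i(\dot c))+o(1)\big)w ,
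\]
with a uniform error.

So the growth on $\Lambda^m$ is at most $\exp\big(t_j\int_c(df_1+\dots+df_m)+o(t_j)\big)$. If $\lambda_m\ne\lambda_{m+1}$, the largest diagonal entry on $\Lambda^m$ is separated from the others. Then a thin cone about the corresponding axis is invariant, and the bound is attained. It is also attained for $m=n$. For the remaining $m$ it is attained because $d_1+\dots+d_m$ is concave in $m$.
\end{proof}

\section{Coordinates for $\Sigma$-maps}

If $q=0$ then every $\Sigma$-map is constant, and there is nothing to prove. We assume $q\neq0$. All the geometric choices in \S\S\ref{stokes}--\ref{cells} are made on $X$ and lifted to $\wX$. They depend only on $\Sigma$.

\subsection{Stokes curves}\label{stokes}
Let $p\in\wD$, and let $z=r\exp(\sqrt{-1}\,\theta)$ be a coordinate centered at $p$. Continue the roots in $\theta$, and normalize by $f_i(p)=0$. For distinct sheets, Puiseux expansion gives
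\[
f_i-f_j=\operatorname{Re}\big(c_{ij}z^{k_{ij}}+\text{higher powers}\big),\qquad c_{ij}\ne0,\quad k_{ij}\ge1 .
\]
We call $k_{ij}$ the \emph{level} of the pair. The zeros in $\theta$ of the leading term are its \emph{Stokes directions}. They are spaced by $\pi/k_{ij}$.

Tangent to each Stokes direction is one \emph{Stokes curve} $\theta=\theta_C(r)$ of the pair, across which $f_i-f_j$ changes sign. By the implicit function theorem, $\theta_C$ is a convergent power series in a fractional power of $r$. For small $r$, any two Stokes curves coincide or are disjoint. They cut the punctured disc into \emph{regions}, some of which may be cusps. If a region lies between $C$ and $C'$, its \emph{leaves} are the curves $\theta=(1-s)\theta_C(r)+s\theta_{C'}(r)$ for $0\le s\le1$. On a leaf with $0<s<1$, distinct sheets have distinct values of $f_i$.

\begin{lem}\label{leaves}
There is $r_1>0$ such that every leaf is a monotone path from $p$ for $r\le 2r_1$.
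\end{lem}
\begin{proof}
On a compact range of $\theta$ we have $f_i-f_j=r^{k_{ij}}\,u\prod_{C''}(\theta-\theta_{C''}(r))$. Here $C''$ runs over finitely many Stokes curves of the pair, and $u$ is a nowhere vanishing analytic function of $\theta$ and of a fractional power of $r$. On a leaf,
\[
\theta-\theta_{C''}=(1-s)(\theta_C-\theta_{C''})+s(\theta_{C'}-\theta_{C''}).
\]
The two differences do not have opposite signs. Each is zero or a Puiseux series in $r$ with non-negative exponents. So either $f_i-f_j$ vanishes along the leaf, or $r\frac{d}{dr}\log|f_i-f_j|\ge k_{ij}-o(1)$, uniformly in $s$.
\end{proof}

For a region $W$, let $P_W$ be the parabolic subgroup of $\GL_n$ defined by $g_{ij}=0$ whenever $f_i>f_j$ on $W$. Fix a direction $\theta_0$ which is not a Stokes direction, and let $\theta_1<\dots<\theta_m$ be the Stokes directions in $(\theta_0,\theta_0+2\pi)$. Let $U_a$ be the unipotent group whose off-diagonal entries are at the positions $(i,j)$ such that $f_i<f_j$ just before the direction $\theta_a$ and $f_i>f_j$ just after it. Let $P$ be the parabolic subgroup of the region containing the direction $\theta_0+2\pi$. This is the region of $\theta_0$ again, with its roots renumbered by a permutation matrix $\sigma$.

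\subsection{The closing equation}\label{closing}
We shall see that a $\Sigma$-map near $p$ is given by a solution of
\begin{equation}\label{close}
\sigma u_1u_2\cdots u_m\in P,\qquad u_a\in U_a .
\end{equation}
Call the entry $(i,j)$ of $u_a$ \emph{bound} if $\theta_a$ is the last Stokes direction of this pair. Call the other off-diagonal entries \emph{free}.

\begin{lem}\label{rational}
There is an integer polynomial $D_p$ in the free entries with the following property. Over any commutative ring, \eqref{close} holds if and only if $D_p$ is a unit and the bound entries are given by certain fixed elements of $\Z[\text{free entries}][1/D_p]$.
\end{lem}
\begin{proof}
We use induction on the number of sheets. For the induction, we replace $\sigma$ by an arbitrary invertible matrix, treated as a parameter. We also allow any range of directions of length at least $\pi/k_0$, where $k_0$ is the smallest level. For one sheet there is no equation.

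Group the sheets into clusters by the equivalence relation $k_{ij}>k_0$, and let $L$ be the group of matrices which are block diagonal for the clusters. For indices in different clusters, $c_{ij}$ depends only on the two clusters. Hence $P=N^-(P\cap L)$, where $N^-$ is the unipotent radical of a parabolic subgroup with Levi factor $L$. Let $N$ be the opposite radical.

Consider the last window of directions of length $\pi/k_0$. Each pair of distinct clusters has exactly one Stokes direction in it, and all bound entries belong to it. For $\theta_a$ in the window, write $u_a=\nu_a\ell_a$ with $\nu_a\in U_a\cap N$ and $\ell_a\in U_a\cap L$. Each group $U_a\cap N$ consists of whole cluster blocks, so it is normalized by $L$. These groups partition the entries of $N$, so multiplication identifies their product with $N$. The product of the $u_a$ over the window is therefore $\nu\ell$, where $\ell=\prod\ell_a$. For fixed $\ell_a$, the entries between distinct clusters are polynomial coordinates for $\nu\in N$.

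Let $g$ be the product of the factors preceding the window. It involves only free entries. The equation reads $g\nu\ell\in N^-(P\cap L)$. It holds if and only if $g=\nu^-\ell'\nu^{-1}$ for some $\nu^-\in N^-$ and $\ell'\in L$, and $\ell'\ell\in P\cap L$.

Such a factorization of $g$ exists exactly when certain principal minors of $g$ are units, and then it determines $\nu$ and $\ell'$. The condition $\ell'\prod\ell_a\in P\cap L$ is an equation of the same kind for each cluster, whose levels exceed $k_0$. By induction it determines the bound entries within the clusters. Then $\nu$ determines the remaining ones. Take for $D_p$ the product of the numerators of all the minors that were inverted.
\end{proof}

\begin{prop}\label{local}
There is $r_0>0$ such that every $\Sigma$-map has the following form near $p$. There are a basis $\ee$ and a solution $(u_a)$ of \eqref{close} over $\OO$ such that, for $0\le a\le m$, the basis $\ee u_1\cdots u_a$ is a chart on the part $r\le r_0$ of the closure of every region whose limiting directions include $\theta_a$.
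\end{prop}
\begin{proof}
Consider a leaf, possibly a Stokes curve, and let $x$ be its point at radius $r_1$. Lemma \ref{along} gives a chart $\ee'$ along the leaf, and Lemma \ref{lens} gives a chart $\ee'g$ on a disc about $x$. By Lemma \ref{factor}, the basis $\ee'g_+=(\ee'g)g_-^{-1}$ is a chart at $p$ and on a smaller disc about $x$, which is independent of $h$. By Lemmas \ref{between} and \ref{along}, it is a chart, up to radius $r_1$, on every leaf which meets the circle $r=r_1$ in this smaller disc.

Cover the leaves by finitely many of the open intervals so obtained. For each two overlapping intervals, fix a common leaf which is not a Stokes curve. Let $\eta>0$ be the least gap between the values $f_i$ of distinct sheets on these leaves at radius $r_1$, and put $\mathfrak a=\{a\in\OO:|a|\le\exp(-\eta)\}$. The bases attached to leaves of one region $W$ then differ by matrices in $\GL_n(\OO)$ which lie in $P_W$ modulo $\mathfrak a$. Call a basis \emph{adapted to $W$} if it differs from these bases by such a matrix.

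Choose $r_0\le r_1$ so that $|f_i-f_j|\le\eta$ for $r\le r_0$. The matrices just described then lie in $G(\overline W\cap\{r\le r_0\})$. So every basis adapted to $W$ is a chart on $\overline W\cap\{r\le r_0\}$.

Let $W,W'$ be consecutive regions, separated by $C$. The interval containing $C$ provides a basis adapted to both. We have $P_W=U_C(P_W\cap P_{W'})$, where $U_C$ is the unipotent group of entries $(i,j)$ with $f_i<f_j$ on $W$ and $f_i>f_j$ on $W'$. So any basis adapted to $W$ becomes adapted to both regions after right multiplication by an element of $U_C(\OO)$.

Do this successively for the Stokes curves tangent to $\theta_a$. Each pair changes order at most once there. So the later factors preserve adaptedness to the earlier regions, and the product $u_a$ of the factors lies in $U_a(\OO)$.

Start from a basis $\ee$ adapted to the region of $\theta_0$, and go once around $p$. We return to the same region, so \eqref{close} holds modulo $\mathfrak a$. By Lemma \ref{rational}, we can change the bound entries by elements of $\mathfrak a$ to make it hold exactly. This does not affect adaptedness.
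\end{proof}

By Proposition \ref{limit} some $\Sigma$-map exists. Hence $D_p\ne0$.

\subsection{Cells and transition matrices}\label{cells}
Cut the disc $r\le r_0/2$ about $p$ into $m+1$ sectors by rays separating the directions $\theta_0,\dots,\theta_m$. These rays are the \emph{radial edges}. After decreasing $r_0$, each of them lies in the interior of one region, apart from its initial point.

Triangulate the complement of all these discs, with small mesh and with angles bounded below, so that the ends of the radial edges are vertices. The \emph{cells} are the triangles and the sectors. On each cell fix a numbering of the roots and their primitives. For a small enough mesh, there are $\delta,\kappa>0$ with the following properties.

\begin{enumerate}
\item[(a)] Every $\Sigma$-map has a chart on each cell, and on the sectors these are the charts of Proposition \ref{local}. The transition matrix across an edge $\epsilon$ is $g_\epsilon=d_\epsilon(1+y_\epsilon)$. Here $d_\epsilon$ is an isometry which is block diagonal for the sheets, $y_\epsilon$ has zero diagonal blocks, and $|y_\epsilon|_v\le\exp(-\delta)$ at each endpoint $v\notin\wD$ of $\epsilon$.
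\item[(b)] Each $f_i-f_j$ oscillates by at most $\delta/2$ along each non-radial edge.
\item[(c)] For each vertex $v\notin\wD$ and each ordered pair of distinct sheets $I,J$, there is a non-radial edge $\epsilon(v,I,J)$ at $v$ at whose other end $f_I-f_J$ is smaller by at least $\kappa$.
\end{enumerate}

Blocks and sizes of transition matrices are understood after matching the roots and primitives of the two cells. This matching is done by a fixed monomial matrix over $k$.

To check (a), note that by Lemma \ref{lens} and Proposition \ref{local}, the charts on the two sides of a non-radial edge can be chosen valid on a common ball about the edge, of a radius independent of the mesh. The function $f_I-f_J$ has no critical points, so somewhere on this ball it exceeds its values on the edge by a definite amount $\delta$. On a radial edge, the transition matrix is, up to renumbering, an $\OO$-point of $P_W$ for the region $W$ containing the edge. This gives (a) there too, after decreasing $\delta$. As $\delta$ is independent of the mesh, we obtain (b).

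At an interior vertex, (c) holds because the angles between consecutive edges are bounded away from $\pi$. A vertex on a boundary circle either has a lower neighbor on that circle, or is close to a local minimum of $f_I-f_J$ on it. For small $r_0$, the leading Puiseux term shows that at such a minimum $f_I-f_J$ decreases in the outward direction, and that its gradient is normal to the circle. So an outward edge works. Finally $\kappa$ can be chosen uniformly because $X$ is compact.

A \emph{cocycle} is a collection of transition matrices whose product around every vertex is the identity. Since $\wX$ is simply connected, a cocycle determines a basis on each cell, once the basis on one cell is given.

\subsection{Solving the vertex equations}
Let $\mathcal G$ be the graph of non-radial edges in $\wX$. It is connected, infinite and locally finite. Exhaust its vertices by finite sets $\emptyset=V_0\subset V_1\subset\cdots$ whose complements have only infinite components. For $v\in V_j\setminus V_{j-1}$, let $\tau(v)$ be the first edge of a shortest path from $v$ to the complement of $V_j$ which avoids $V_{j-1}$. The edges $\tau(v)$ form an oriented forest in which only finitely many vertices flow into any given vertex.

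To each vertex $v$ of $\mathcal G$ we attach the \emph{unknowns} $d_{\tau(v)}$ and the $(I,J)$ blocks of the matrices $y_{\epsilon(v,I,J)}$. No block is attached to two vertices. The \emph{coordinates} $T_1,T_2,\dots$ are
\begin{itemize}
\item the free entries at each $p\in\wD$;
\item the entries of the diagonal blocks of the remaining $d_\epsilon$, for $\epsilon$ in $\mathcal G$;
\item the entries of the remaining off-diagonal blocks of the $y_\epsilon$, for $\epsilon$ in $\mathcal G$.
\end{itemize}
We scale the last two kinds by elements of $k$ so that the bounds in (a) read $|T_i|\le1$.

Let $S$ be the multiplicative set generated by the $D_p$ and by the determinants of the diagonal blocks of coordinates. Give $k(T_1,T_2,\dots)$ the Gauss norm, for which the norm $\|\cdot\|$ of a polynomial is the largest absolute value of a coefficient. Elements of $S$ have norm one. Let $\KK$ be the completion of this field, and let $R\subset\KK$ be the closure of $k[T][S^{-1}]$.

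Let $R'$ be either $R$ or a complete valued field. A sequence $c=(c_i)$ in the unit ball of $R'$ is \emph{admissible} if every element of $S$ takes at $c$ a value invertible in the unit ball. The sequence $T$ is admissible in $R$. An admissible $c$ in a field $K$ defines a norm non-increasing homomorphism $s_c:R\to K$.

\begin{prop}\label{solve}
For every admissible $c$ in $R'$ there is a unique cocycle over $R'$ with coordinates $c$ which satisfies the bounds in \textup{(a)} and whose radial matrices come from solutions of \eqref{close}. The cocycle with coordinates $c$ in $K$ is the image under $s_c$ of the cocycle with coordinates $T$.
\end{prop}
\begin{proof}
Lemma \ref{rational} determines the radial matrices, and they satisfy the equations at the points of $\wD$. At any other vertex $v$, move all the factors $d_\epsilon^{\pm1}$ to the left in the product around $v$. The product becomes
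\[
\Pi_v\Big(1+\sum_\epsilon\pm y_\epsilon'+Q_v\Big).
\]
Here $\Pi_v$ is the product of the $d_\epsilon^{\pm1}$, and $y'_\epsilon$ is a conjugate of $y_\epsilon$ by a product of such matrices. The term $Q_v$ is a convergent sum of monomials of degree at least two in the $y'_\epsilon$. Separating diagonal and off-diagonal blocks, the equation at $v$ is equivalent to
\begin{align}
\Pi_v&=(1+Q_v^{\rm diag})^{-1},\label{eqd}\\
\sum_\epsilon\pm y'_\epsilon&=-Q_v^{\rm off}.\label{eqo}
\end{align}

Consider the set of all values of the unknowns for which each $d_{\tau(v)}$ is an isometry and each off-diagonal block attached to $v$ has size at most $\exp(-\delta)$ at $v$. By (c), the size of that block at the other end of its edge is smaller by a factor $\exp(-\kappa)$. Define the distance between two such values as the supremum of the sizes of the differences of the unknowns, each measured at its own vertex. This is a complete metric.

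Define a self-map $\Phi$ of this space as follows. The new $d_{\tau(v)}$ are found by solving \eqref{eqd}, with the old values on the right-hand side. This is done recursively along the forest, and each $d_{\tau(v)}$ is a finite product of isometries. The new $(I,J)$ block attached to $v$ is found by solving the $(I,J)$ block of \eqref{eqo} for it, using the old values everywhere else.

Suppose the old values change by at most $\varepsilon$. Then $Q_v$ changes by at most $\varepsilon\exp(-\delta)$. By the ultrametric inequality, so do the new $d_{\tau(v)}$. In \eqref{eqo}, the change of the conjugating matrices has an effect of at most $\varepsilon\exp(-\delta)$. The other unknown $(I,J)$ blocks which occur linearly are attached to neighbors of $v$, so at $v$ they change by at most $\varepsilon\exp(-\kappa)$. Hence $\Phi$ is a contraction. Its fixed points are exactly the required cocycles. The last assertion follows from uniqueness.
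\end{proof}

\begin{cor}\label{param}
Every admissible $c$ in a complete valued field $K$ defines a $\Sigma$-map $h_c:\wX\to\B(K)$. Every $\Sigma$-map to $\B(K)$ is $h_c$ for some $c$, up to the action of $\GL_n(K)$.
\end{cor}
\begin{proof}
The cocycle gives a basis on each cell, starting from the standard basis on a fixed cell. Define $h_c$ on each cell by \eqref{chart}. On a non-radial edge, $|y_\epsilon|_x<1$ by (a) and (b). On a radial edge, $|y_\epsilon|_x<1$ except at $p$, where $|y_\epsilon|_p\le1$. So the definitions agree along the edges, and $h_c$ is continuous. The strict inequalities show that the chart of a cell remains a chart near each of its boundary points outside $\wD$. So $h_c$ is a $\Sigma$-map.

Conversely, by (a) and Proposition \ref{local}, the charts of any $\Sigma$-map give a cocycle as in Proposition \ref{solve}, with admissible coordinates.
\end{proof}

\begin{defn}[Defining $h_\Sigma$]
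The map $h_\Sigma:\wX\to\B(\KK)$ is the $\Sigma$-map with coordinates $T$. Its chart on each cell lies in $\GL_n(R)$.
\end{defn}

\section{Domination by folding maps}

The homomorphism $s_c$ carries the charts of $h_\Sigma$ to those of $h_c$. It is not defined on the field $\KK$, so it does not act on most apartments. We shall nevertheless extend it to the whole building.

\subsection{Specializing one coordinate}
Let $F$ be a valued field with valuation ring $\OO$, and let $c\in\OO$. Give $F(T)$ the Gauss norm, and put
\[
A=\{P/Q:\ P,Q\in F[T],\ |Q(c)|=\|Q\|\ne0\}.
\]
Evaluation at $c$ is a norm non-increasing homomorphism $s:A\to F$. The unit ball $A^\circ$ of $A$ is the localization of $\OO[T]$ at the maximal ideal $(\mm,T-c)$.

\begin{lem}\label{onestep}
There is a folding map $\psi:\B(F(T))\to\B(F)$ with the following property. If $\ee\in\GL_n(A)$ is orthogonal for $N$, then $s(\ee)$ is orthogonal for $\psi(N)$, with the same lengths.
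\end{lem}
\begin{proof}
We first show that every $N$ has an orthonormal basis in $\GL_n(A)$. Write $N(w)=\|gw\|$ with $g\in\GL_n(F(T))$. Multiplying by a polynomial of norm one, we may assume that $g$ has polynomial entries. Put
\[
M=\{w\in F[T]^n:\ gw\in\OO[T]^n\}.
\]
Choose $a\in F^*$ with $M\subset a\,\OO[T]^n$, and a non-zero $b\in\OO$ such that $abg$ has entries in $\OO[T]$. Then $M$ is isomorphic to the kernel of the map
\[
\OO[T]^{2n}\to\OO[T]^n,\qquad (w,w')\mapsto abgw-bw' .
\]
A polynomial ring in one variable over a valuation ring is coherent \cite[Theorem 7.3.3]{Gl} and has weak global dimension at most two \cite{Je}. So this kernel is finitely presented and flat, hence projective. Its localization $\{w\in A^n:N(w)\le1\}$ is therefore free over $A^\circ$.

A basis $\ee$ of this module is a basis of $A^n$ over $A$. It also generates the unit ball of $N$ over the valuation ring of $F(T)$, because every vector is a polynomial vector divided by a polynomial of norm one. So $\ee$ is orthonormal.

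Let $\psi(N)$ be the norm for which $s(\ee)$ is orthonormal. Two choices of $\ee$ differ by an element of $\GL_n(A^\circ)$, which $s$ maps into $\GL_n(\OO)$. So $\psi$ is well defined. Rescaling basis vectors by elements of $F^*$ gives the stated property. In particular, $\psi$ maps the apartment of any $\ee\in\GL_n(A)$ onto an apartment, preserving $\vd$.

It remains to see that these apartments contain all germs of Weyl chambers. The ring $A^\circ/\mm A^\circ$ is a discrete valuation ring, and its fraction field is the residue field of $F(T)$. So every complete flag over that field has an adapted basis in $\GL_n(A^\circ/\mm A^\circ)$. Lift this matrix to $\GL_n(A^\circ)$, and multiply $\ee$ by it.
\end{proof}

\subsection{Specializing all the coordinates}

\begin{prop}\label{fold}
Let $c$ be admissible in a complete valued field $K$. There is a folding map $\psi:\B(\KK)\to\B(K)$ with the following property. If $\ee\in\GL_n(R)$ is orthogonal for $N$, then $s_c(\ee)$ is orthogonal for $\psi(N)$, with the same lengths.
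\end{prop}
\begin{proof}
Put $K_m=K(T_1,\dots,T_m)$, with the Gauss norm. Lemma \ref{onestep}, applied with $T_m\mapsto c_m$, gives a folding map $\B(K_m)\to\B(K_{m-1})$ which is the identity on $\B(K_{m-1})$. The composites $\B(K_m)\to\B(K)$ are therefore compatible.

The field $\KK$ embeds isometrically in the completion of $\bigcup K_m$. A small perturbation of an orthonormal basis is still orthonormal and has the same reduction. So every point of $\B(\KK)$, and every germ of a Weyl chamber, is defined over some $K_m$. We obtain a folding map $\psi$.

Let $\ee\in\GL_n(R)$ be orthogonal for $N$. Approximate it by a matrix $\ee'$ over $k[T][S^{-1}]$. If the approximation is close enough, we may replace $\ee$ by $\ee'$ and $s_c(\ee)$ by $s_c(\ee')$ without changing either of the two norms in question. Also $\det\ee'$ is then a unit of $R$, so $|s_c(\det\ee')|=\|\det\ee'\|$.

Thus the denominators of $\ee'$, and the numerator of $\det\ee'$, are polynomials $Q$ with $|Q(c)|=\|Q\|$. Specializing a variable never increases the Gauss norm. So their norms are unchanged at each stage of the specialization. Hence at each stage the matrix belongs to the group $\GL_n(A)$ of Lemma \ref{onestep}, and that lemma gives the result.
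\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h$ be a $\Sigma$-map. By Corollary \ref{param}, $h=g\cdot h_c$ for some $g\in\GL_n(K)$ and some admissible $c$. By Proposition \ref{solve}, the charts of $h_c$ are the images under $s_c$ of the charts of $h_\Sigma$. So the map $\psi$ of Proposition \ref{fold} satisfies $\psi\circ h_\Sigma=h_c$. Then $g\psi$ is a folding map and $h=g\psi\circ h_\Sigma$.
\end{proof}

\section{Domination in the length spectrum}

\subsection{The bound for all spectral curves}

\begin{proof}[Proof of Corollary \ref{bound}]
For each $\gamma$, the maps $h_\Sigma\circ\gamma^{\pm1}$ are $\Sigma$-maps, so $h_\Sigma$ dominates them. Hence the function $\vd(h_\Sigma(x),h_\Sigma(y))$ is $\Gamma$-invariant. The limit $\vec L_\Sigma(\gamma)$ then exists by subadditivity of each $d_1+\dots+d_m$.

Any accumulation point of $\vec\ell_{\rho_j}(\gamma)/t_j$ equals $\vec\ell_\rho(\gamma)$ for a limit representation $\rho$ over a Robinson field. By Proposition \ref{limit}, $\rho$ has an equivariant $\Sigma$-map $h$. The spectral radius formula on exterior powers gives $\vec\ell_\rho(\gamma)=\lim\frac1m\vd(h(\gamma^mx),h(x))$. Now apply Theorem \ref{main}.
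\end{proof}

\subsection{Equivariant coordinates}

\begin{prop}\label{equivariant}
Let $\Sigma$ be reduced and irreducible. Then Proposition \ref{solve} and Corollary \ref{param} hold for cocycles on $X$ and equivariant $\Sigma$-maps, with finitely many coordinates. In particular, for the corresponding ring $R$ there is a representation $\rho_\Sigma:\Gamma\to\GL_n(R)$ with an equivariant $\Sigma$-map that dominates every equivariant $\Sigma$-map.
\end{prop}
\begin{proof}
Use the same cells on $X$. A cocycle on $X$ defines a representation together with an equivariant map. Only the forest needs to be changed.

The matrices $d_\epsilon$ are now diagonal, and \eqref{eqd} is one scalar equation for each vertex of the lift of the graph of non-radial edges to $\Sigma$. This lift is finite and connected. Choose a spanning tree in it, oriented towards a root. Take as unknowns the diagonal entries on the edges of the tree, and omit the equation at the root. The contraction argument applies as before.

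At the fixed point, the product around each vertex of $X$ is the identity, except possibly for one diagonal entry at one vertex. Each edge contributes inverse factors at its two ends, so the determinants of all these products multiply to one. Hence the omitted equation holds too. The rest of the proof, including \S4, is unchanged.
\end{proof}

\subsection{Generic spectral curves}
For $q$ outside a proper algebraic subset, $\Sigma$ is smooth and connected, and the monodromy group of $\Sigma\to X$ is the full symmetric group. Let $\Lambda_q\subset\R$ be the $\Q$-span of the periods of $\operatorname{Re}\lambda$ on $\Sigma$. Put $d=(n^2-1)(2g-2)$. This is both the real dimension of the Hitchin base and the complex dimension of the character variety.

The map $q\mapsto[\operatorname{Re}\lambda]\in H^1(\Sigma,\R)$ is an immersion on the smooth locus. Indeed, its derivative in a non-zero direction is the class of the real part of a non-zero holomorphic $1$-form on $\Sigma$. Its image lies in the rational subspace of classes with trace zero, which has dimension $d$. So $\dim_\Q\Lambda_q=d$ for almost every $q$. We fix a point $q$ with all these properties.

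\begin{lem}\label{values}
Let $h$ be a $\Sigma$-map which is equivariant for $\rho:\Gamma\to\GL_n(K)$. Then, for each $\gamma$, the coefficients of the characteristic polynomial of $\rho(\gamma)$ have absolute values in $\{0\}\cup\exp\Lambda_q$.
\end{lem}
\begin{proof}
We may assume that $K$ is algebraically closed. Since $\sum f_i$ is locally constant, $|\det\rho|=1$. After twisting by a character of absolute value one, we may assume that $\rho$ takes values in $\SL_n(K)$.

\emph{The representation $\rho$ is irreducible.} Suppose that $w\in\Lambda^mK^n$ represents an invariant subspace, with $0<m<n$. The continuous function $\varphi(x)=\log h(x)(w)$ is locally a maximum of harmonic functions outside $\wD$. So it is subharmonic. Deck transformations change it by constants. Its Laplacian is thus a non-negative measure on $X$ of total mass zero, and $\varphi$ is harmonic. On some open set, $\varphi$ is a sum of $m$ of the $f_i$ and a constant. The corresponding sum of $m$ roots is therefore single-valued on $X$. As the monodromy group is the full symmetric group, two roots must coincide, which is false.

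Let $K_0\subset K$ be the algebraic closure of the field generated over $\Q$ by the traces of $\rho$. By irreducibility we may conjugate $\rho$ into $\SL_n(K_0)$. The transcendence degree of $K_0$ is at most $d$. Elements whose absolute values are multiplicatively independent are algebraically independent over $\Q$. So $\Lambda_0=\log|K_0^*|$ is a $\Q$-vector space of dimension at most $d$. It suffices to show that $\Lambda_q\subset\Lambda_0$, since the two spaces are then equal.

\emph{The residual monodromy.} Let $\Sigma^\circ$ be the part of $\Sigma$ over $X\setminus\Delta$. Two charts on an open set differ by a matrix whose off-diagonal entries have size less than one, because a non-constant harmonic function has no local maximum. So the diagonal entries of transition matrices multiply modulo $1+\mm$. They define a homomorphism
\[
\mu_h:H_1(\Sigma^\circ,\Z)\to K^*/(1+\mm).
\]
Up to sign, $\log|\mu_h|$ is the period homomorphism of $2\operatorname{Re}\lambda$.

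We claim that $\mu_h=\mu_{h'}$ for any two $\rho$-equivariant $\Sigma$-maps. The function $d_1(h(x),h'(x))$ descends to $X$. Locally it is $\max_{i,j}(\log|g_{ij}|+f_i-f_j)$, where $g$ compares charts of $h$ and $h'$. So it is subharmonic, hence constant. The terms with $i\neq j$ are then strictly smaller than this constant. Consequently the diagonal entries which attain the maximum define a non-zero morphism between the two residual local systems of rank one. As $\Sigma^\circ$ is connected, this morphism is an isomorphism. The claim follows.

Suppose now that some value of $\mu_h$ is represented by $u\in K^*$ with $\log|u|\notin\Lambda_0$. Then $|\sum a_iu^i|=\max|a_i||u|^i$ for $a_i\in K_0$. So $u\mapsto2u$ defines an isometric automorphism of $K_0(u)$ over $K_0$. By amalgamation of non-archimedean fields, there are two isometric embeddings of $K$ in one field whose restrictions to $K_0(u)$ differ by this automorphism. They turn $h$ into two $\rho$-equivariant $\Sigma$-maps, whose residual monodromies differ by the factor $2\notin1+\mm$. This contradicts the claim.
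\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
It suffices to show that every limit $\rho$ of a sequence $\rho_j\in\mathcal F_{t_j\cdot q}$ over a Robinson field $\mathbb F$ satisfies $\vec\ell_\rho=\vec\ell_{\rho_\Sigma}$. By Propositions \ref{limit} and \ref{equivariant}, $\rho$ is conjugate to $s_c\circ\rho_\Sigma$ for some admissible $c$. Let $F\in R$ be a coefficient of the characteristic polynomial of $\rho_\Sigma(\gamma)$.

For $0<r\le1$, give $\mathbb F(T)$ the absolute value defined by
\[
\Big|\sum_\alpha a_\alpha(T-c)^\alpha\Big|_r=\max_\alpha|a_\alpha|\,r^{|\alpha|}.
\]
The sequence $T$ is admissible in the completion of this field. So it defines an equivariant $\Sigma$-map, and Lemma \ref{values} shows that $|F|_r$ lies in a countable set independent of $r$.

Put $|F|_0=|s_c(F)|$. The function $r\mapsto|F|_r$ is continuous on $[0,1]$, since this holds for elements of $k[T][S^{-1}]$ and passes to uniform limits. It is therefore constant. As $|F|_1=\|F\|$, we obtain $|s_c(F)|=\|F\|$.

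The characteristic polynomials of $\rho(\gamma)$ and $\rho_\Sigma(\gamma)$ thus have the same Newton polygon, and so $\vec\ell_\rho(\gamma)=\vec\ell_{\rho_\Sigma}(\gamma)$. The last assertion of the theorem follows because the Hitchin representation belongs to $\mathcal F_{t\cdot q}$.
\end{proof}

\begin{thebibliography}{KNPS2}

\bibitem[BG1]{BG1} P. Barman and S. Gupta, \emph{Dominating surface-group representations via Fock--Goncharov coordinates}, arXiv preprint, 2024.

\bibitem[BG2]{BG2} P. Barman and S. Gupta, \emph{Entropy and domination for quasi-Hitchin representations}, arXiv:2608.27939.

\bibitem[Bo]{Bo} P. Boalch, \emph{Topology of the Stokes phenomenon}, Proc. Sympos. Pure Math. 103.1, Amer. Math. Soc., 2021.

\bibitem[CGGS]{CGGS} R. Casals, E. Gorsky, M. Gorsky and J. Simental, \emph{Algebraic weaves and braid varieties}, Amer. J. Math. 146 (2024).

\bibitem[DL]{DL} S. Dai and Q. Li, \emph{Domination results in $n$-Fuchsian fibers in the moduli space of Higgs bundles}, arXiv:2005.13960.

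\bibitem[DDW]{DDW} G. Daskalopoulos, S. Dostoglou and R. Wentworth, \emph{On the Morgan--Shalen compactification of the $\SL(2,\C)$ character varieties of surface groups}, Duke Math. J. 101 (2000).

\bibitem[DT]{DT} B. Deroin and N. Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016); arXiv:1311.2919.

\bibitem[FW]{FW} B. Farb and M. Wolf, \emph{Harmonic splittings of surfaces}, Topology 40 (2001).

\bibitem[GMN]{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).

\bibitem[Gl]{Gl} S. Glaz, \emph{Commutative coherent rings}, Lecture Notes in Math. 1371, Springer, 1989.

\bibitem[Je]{Je} C. U. Jensen, \emph{On homological dimensions of rings with countably generated ideals}, Math. Scand. 18 (1966).

\bibitem[KNPS1]{KNPS1} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).

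\bibitem[KNPS2]{KNPS2} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, \emph{Constructing buildings and harmonic maps}, in Algebra, geometry, and physics in the 21st century, Progr. Math. 324, Birkh\"auser, 2017.

\bibitem[KPS]{KPS} L. Katzarkov, P. Pandit and C. Simpson, \emph{Reduction for $SL(3)$ pre-buildings}, arXiv preprint, 2016.

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006.

\bibitem[Ku]{Ku} T. Kuwagaki, \emph{On the generic existence of WKB spectral networks/Stokes graphs}, arXiv preprint, 2024.

\bibitem[LTW]{LTW} J. Loftin, A. Tamburelli and M. Wolf, \emph{Limits of cubic differentials and buildings}, arXiv preprint, 2022.

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).

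\bibitem[Pa1]{Pa1} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262, Amer. Math. Soc., 2000.

\bibitem[Pa2]{Pa2} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem[SS]{SS} N. Sagman and P. Smillie, \emph{Local asymptotics for Hitchin's equations and high energy harmonic maps}, arXiv preprint, 2025.

\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. 75 (1992).

\end{thebibliography}
\end{document}
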